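\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\pt}{[\mathrm{pt}]}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\CH}{CH}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
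\newtheorem{example}[theorem]{Example}

\title{Abel--Jacobi maps of lines and conics on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the intermediate Jacobian of 1-cycles of a Fano manifold, of any dimension and any Picard number, is generated by the families of rational curves of anticanonical degree at most 2. The same holds for every rationally connected manifold with nef anticanonical class.

More generally, for even $p$, every nonzero class of Hodge type $(p,1)$ induces a nonzero holomorphic form on a family of rational curves of anticanonical degree at most $p$. This bound does not depend on the dimension, and it is optimal for $p=2,4,6$. The proof uses no classification. It is a recursive bend-and-break argument on spaces of genus 0 stable maps.
\end{abstract}

\tableofcontents

\section{Introduction}

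Clemens and Griffiths \cite{CG72} identified the intermediate Jacobian of a cubic threefold with the Albanese variety of its surface of lines. The Abel--Jacobi maps of lines and conics have since been studied on one family of Fano threefolds after another, often for the general member (see e.g.\ \cite{BM79}, \cite{Wel81}, \cite{Let84}, \cite{CV86}, \cite{IM06}, and the survey \cite{CZ19}). For Fano complete intersections of any dimension, the cylinder homomorphism of the variety of lines is surjective onto the middle homology, by Shimada \cite{Shi90} over $\QQ$ and by Voisin \cite{Voi20} over $\ZZ$. These results rely on explicit descriptions of the varieties.

Less is known for an arbitrary Fano manifold $X$ of dimension $n$. Call $-K_X\cdot C$ the \emph{degree} of a curve $C$, and let
\[
J(X)=J^{2n-3}(X)=H^{2,1}(X)^{\vee}/H_3(X,\ZZ)
\]
be the intermediate Jacobian of 1-cycles. By \cite{Cam92} and \cite{KMM92}, $X$ is connected by chains of rational curves of degree at most $n+1$. Such curves therefore generate $\CH_1(X)_\QQ$ (\cite[IV.3.13.3]{Kol96}), and their families generate $J(X)$. Tian and Zong \cite{TZ14} proved that rational curves generate $\CH_1$ of a rationally connected manifold over $\ZZ$, with no bound on the degree. We know of no general bound better than $n+1$ in the literature, although degree 2 suffices in the classical examples.

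\begin{question}\label{ques}
Is the intermediate Jacobian $J(X)$ of every Fano manifold generated by its anticanonical lines and conics?
\end{question}

In this paper we answer this question affirmatively.

\subsection{Main results}

By a \emph{family of rational curves} on $X$ we mean a family of genus 0 stable maps to $X$ over a smooth connected projective variety $S$, whose general member is irreducible and nonconstant. It induces an Abel--Jacobi homomorphism $\Alb(S)\to J(X)$.

\begin{theorem}\label{thm-intro-J}(= Theorem \ref{thm-J})
Let $X$ be a smooth complex projective rationally connected variety with $-K_X$ nef, for instance a Fano manifold. Then there are finitely many families $S_1,\dots,S_l$ of rational curves of degree at most $2$ such that
\[
\Alb(S_1)\times\dots\times\Alb(S_l)\longrightarrow J(X)
\]
is surjective.
\end{theorem}

This is the case $p=2$ of the next theorem. For a family $\pi:\cC\to S$, $f:\cC\to X$, we have the \emph{cylinder map} $\pi_*f^*:H^{p,1}(X)\to H^0(S,\Omega_S^{p-1})$.

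\begin{theorem}\label{thm-intro-p}(= Theorem \ref{thm-p})
Let $X$ be as in Theorem \ref{thm-intro-J}, and let $p\geq 2$ be even. Then there are finitely many families $S_1,\dots,S_l$ of rational curves of degree at most $p$ such that the cylinder map
\[
H^{p,1}(X)\longrightarrow\bigoplus_{i=1}^l H^0(S_i,\Omega^{p-1}_{S_i})
\]
is injective.
\end{theorem}

The bound $p$ cannot be lowered for $p=2,4,6$ (Example \ref{ex-sharp}). We record two consequences.

\begin{corollary}(= Corollary \ref{cor-lines})
Suppose $-K_X=rH$ with $H$ an ample divisor, and let $p$ be even with $2\le p<2r$. Then $H^{p,1}(X)$ injects into the holomorphic forms on families of rational curves with $H\cdot C=1$. In particular, the intermediate Jacobian of every Fano manifold of index $2$ is generated by its lines.
\end{corollary}

\begin{corollary}(= Corollary \ref{cor-chow})
On a smooth projective rationally connected threefold with $-K_X$ nef, every homologically trivial $1$-cycle is rationally equivalent to an integral combination of rational curves of degree at most $2$.
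\end{corollary}

Let us describe the proof. Fix $0\neq\gamma\in H^{p,1}(X)$, and denote by $\eta(C)$ the $(p-1)$-form that it induces on the parameter space of a moving curve $C$. On a family of rational curves with two marked points $x,z$ there is a relation
\begin{equation}\label{eq-intro}
z^*\gamma-x^*\gamma=\psi\,\eta+\text{boundary terms},
\end{equation}
where $\psi$ is the cotangent line class at $x$. When $x$ is fixed, $\psi$ is positive. So if both points are fixed, $\eta\neq0$, and the family is large enough, then the curve has to break, and a piece that breaks off has $\eta\neq 0$.

One such step only gives a degree bound depending on $n$. We repeat it, each time joining a general point of $X$ to the moving end of the curves already produced. After $m$ steps we have rational curves of total degree at most $pm+n$, with a nonzero wedge product of $m$ of their forms $\eta$. The point is that the error $n$ does not grow with $m$. If $p$ is even the forms have odd degree, so the $m$ factors come from $m$ different curves. Taking $m=n+1$ proves the theorem.

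The argument is a variant of Mori's bend-and-break \cite{Mor79}. For divisor classes $\gamma$, the relation (\ref{eq-intro}) is due to Lee and Pandharipande \cite{LP04}. The forms $\eta$ on spaces of stable maps were studied by de Jong and Starr \cite{dJS04}. The positivity of $\psi$ is closely related to Givental's map from stable maps to polynomial maps \cite{Giv96}. The final count resembles the chain arguments for Mukai's conjecture in \cite{Wis90} and \cite{BCDD03}, with independence of the forms $\eta$ in place of numerical independence of the curves.

We prove only surjectivity in Theorem \ref{thm-intro-J}, so the classical isomorphism theorems are not recovered. Our method also leaves the following open.

\begin{problem}
Does Theorem \ref{thm-intro-p} hold for odd $p\geq3$? The recursion works for all $p$, but forms of even degree may have nonzero squares.
\end{problem}

\begin{problem}
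For odd $k\geq5$, is all of $H_k(X,\QQ)$ generated by the cylinder classes of families of rational curves of degree less than $k$?
\end{problem}

In Section \ref{sec-recap} we collect the facts on rational curves and on the forms $\eta$ that we use. In Section \ref{sec-two} we prove the relation (\ref{eq-intro}) and the positivity of $\psi$, and we construct curves with fixed ends and $\eta\ne0$. Section \ref{sec-rec} contains the recursion. In Section \ref{sec-main} we deduce the main results and give examples.

\subsection{Notations and conventions}

\begin{enumerate}
\item A \emph{manifold} is a smooth connected complex projective variety. An \emph{alteration} is a surjective generically finite morphism of manifolds. Pull-back by an alteration is injective on cohomology, which is taken with complex coefficients.
\item $X$ is a rationally connected manifold of dimension $n\geq1$ with $-K_X$ nef. Thus $\deg C=-K_X\cdot C\geq0$ for every curve $C$. The class of a point of $X$ is $\pt$.
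\item $K$ and $K'$ denote algebraically closed extensions of $\CC$ of finite transcendence degree, and $\Omega^j_K=\bigwedge^j\Omega_{K/\CC}$. Enlarging the field is injective on forms. If $Y$ is a manifold with $\CC(Y)\subset K$, we regard holomorphic forms on $Y$ as elements of $\Omega^\bullet_K$.
\item A \emph{rational curve over $K$} is a nonconstant morphism $\PP^1_K\to X_K$. All stable maps have genus 0; see \cite{FP97}. By properness of the moduli spaces, finitely many stable maps over $K$ are always the generic members of families of stable maps over some manifold $Y$ with $\CC(Y)\subset K$.
\item For a $K$-point $z$ of a complex scheme, $\CC(z)\subset K$ is the residue field of its image. A point of $X(K)$ is \emph{generic} if its image is the generic point of $X$. The \emph{field of moduli} of a pointed stable map over $K$ is the residue field of its point in the coarse moduli space.
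\item In Sections \ref{sec-recap}--\ref{sec-rec} we fix $p\geq2$ and $0\neq\gamma\in H^{p,1}(X)$.
\end{enumerate}

\section{Recap of rational curves and cylinder forms}\label{sec-recap}

\subsection{Deformations of rational curves}

We say that a map from a nodal curve to $X_K$ \emph{deforms to} $C'$ if it is a member of a flat family over a smooth connected curve over $K$, whose geometric generic member is $C'$. The following facts are standard; see \cite[II.3, II.7, IV.3.9]{Kol96}, and for (iv) also \cite[Proposition 2.4]{TZ14}.

\begin{lemma}\label{lem-facts}\leavevmode
\begin{itemize}
\item[(i)] A rational curve over $K$ through a generic point is free. A free curve has degree at least $2$.
\item[(ii)] At an irreducible free curve of degree $d$, the stack $\Mbar_{0,2}(X)$ is smooth of dimension $d+n-1$, and each evaluation map to $X$ is smooth. If the curve is very free, the evaluation map to $X\times X$ is smooth.
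\item[(iii)] Any finite subset of $X(K)$ lies on a very free rational curve over $K$.
\item[(iv)] Any rational curve over $K$ is the handle of a comb with very free teeth which deforms to an irreducible free curve.
\item[(v)] A two-pointed stable map $(C,\sigma_0,\sigma_\infty,f)$ with $H^1(C,f^*T_X(-\sigma_0-\sigma_\infty))=0$ deforms to an irreducible very free curve, keeping $f(\sigma_0)$ and $f(\sigma_\infty)$ fixed.
\end{itemize}
\end{lemma}

\subsection{The forms \texorpdfstring{$\eta$}{eta}}

Let $Z$ be a 1-cycle on $X_K$. Choose a manifold $Y$ with $\CC(Y)\subset K$ and a class $\cZ\in\CH^{n-1}(Y\times X)$ with generic fibre $Z$. Define
\[
\eta(Z)=\mathrm{pr}_{Y*}\big([\cZ]\cdot\mathrm{pr}_X^*\gamma\big)\in H^{p-1,0}(Y)\subset\Omega^{p-1}_K .
\]
A cycle supported over a proper closed subset of $Y$ contributes a class of positive coniveau, and such a class of type $(p-1,0)$ is zero. The formula also commutes with pull-back by morphisms of manifolds. So $\eta(Z)$ is independent of the choices, and it is additive in $Z$. For a map $C$ from a nodal curve we let $\eta(C)$ be the form of its image cycle. It is the sum of the forms of the nonconstant components.

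\begin{lemma}\label{lem-spec}
Consider a flat family of maps from nodal curves to $X$ over a smooth connected complex variety $U$. The form $\eta$ of the generic member is regular on $U$, and the form of the member at $u\in U(K)$ is $u^*\eta$. In particular, if $C$ deforms to $C'$ and $\eta(C')=0$, then $\eta(C)=0$.
\end{lemma}

\begin{proof}
We may assume that $U$ is open in a manifold $Y$. Let $\cZ$ be the closure of the cycle of the family. Choose a morphism of manifolds $g:Y'\to Y$ inducing $u$. By flatness, the generic fibre of $(g\times\mathrm{id})^*\cZ$ is the class of the member at $u$. This proves the first assertion. For the second, spread the deformation out over a smooth complex variety.
\end{proof}

\subsection{The depth of a form}

\begin{definition}
Let $\CC\subset F\subset K$ be a subfield and $0\neq\Omega\in\Omega^j_K$. We denote by $\depth_F\Omega$ the largest $a\geq0$ for which there are $u_1,\dots,u_a\in F$ with
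\[
\Omega\wedge du_1\wedge\dots\wedge du_a\neq0 .
\]
For $z\in X(K)$ we write $\depth_z\Omega=\depth_{\CC(z)}\Omega$.
\end{definition}

Clearly $\depth_z\Omega\leq n$. If $F\subset F'$, the $K$-span of $dF$ has codimension $\trdeg(F'/F)$ in the $K$-span of $dF'$. Hence
\begin{equation}\label{eq-depth}
\depth_F\Omega\ \leq\ \depth_{F'}\Omega\ \leq\ \depth_F\Omega+\trdeg(F'/F).
\end{equation}

\begin{lemma}\label{lem-depth}
Let $g:D\to M$ be a surjective morphism of manifolds, $c\in H^{k,k}(M)$, and $\Omega$ a holomorphic form on $D$. If $g^*c\cdot\Omega\neq0$ in $H^*(D)$, then $\depth_{\CC(M)}\Omega\geq k$.
\end{lemma}

\begin{proof}
Represent $c$ by a smooth $(k,k)$-form $\alpha$, and write $\alpha$ in local coordinates which are rational functions on $M$. If the depth is less than $k$, the form $g^*\alpha\wedge\Omega$ vanishes identically.
\end{proof}

\section{Rational curves with two marked points}\label{sec-two}

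Let $(C,\sigma_0,\sigma_\infty)$ be a two-pointed stable map over an algebraically closed field. Its \emph{head} is the irreducible component containing $\sigma_0$. The connected components of the closure of the complement of the head are the \emph{branches}. The branch containing $\sigma_\infty$ is the \emph{tail}; the tail is empty if $\sigma_\infty$ lies on the head. The other branches are the \emph{side branches}.

In Sections \ref{sec-relation} and \ref{sec-pos} we consider a family
\[
\pi:\cC\to V,\qquad \sigma_0,\sigma_\infty:V\to\cC,\qquad f:\cC\to X
\]
of two-pointed stable maps over a manifold $V$, with irreducible generic member. Let $\eta$ be its form, and put
\[
x=f\circ\sigma_0,\qquad z=f\circ\sigma_\infty,\qquad L=\sigma_0^*\omega_\pi,\qquad\psi=c_1(L).
\]

\subsection{A relation between the evaluation classes}\label{sec-relation}

Let $j:D\to V$ be a morphism from a manifold which is generically finite onto a divisor. Let $E$ be a nonconstant component of the geometric generic fibre of $j^*\cC$, defined over $\CC(D)$. We call $j_*\eta(E)\in H^{p,1}(V)$ a \emph{component class} of the family. If $E$ lies in the tail, we call it a \emph{tail class}.

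\begin{lemma}\label{lem-relation}\leavevmode
\begin{itemize}
\item[(i)] The class $z^*\gamma-x^*\gamma-\psi\eta$ is a rational combination of tail classes.
\item[(ii)] The class $z^*\gamma-x^*\gamma$ is a rational combination of component classes.
\end{itemize}
\end{lemma}

\begin{proof}
The variety $\cC$ is normal. Choose a rational function $\tau$ on $\cC$ whose divisor on the generic fibre is $\sigma_0-\sigma_\infty$. For a prime divisor $B\subset V$, the closure of the head over the generic point of $B$ has multiplicity one in $\pi^*B$. So we can write
\begin{equation}\label{eq-tau}
\mathrm{div}(\tau)=\sigma_0-\sigma_\infty+\pi^*\Lambda+\Delta,
\end{equation}
where $\Lambda$ is a divisor on $V$, and $\Delta$ is a vertical Cartier divisor containing none of these heads.

Near a point of $\sigma_0$, the family is analytically the product of $V$ and a disc. Hence a component of $\pi^{-1}(B)$ that meets $\sigma_0$ contains $\sigma_0(B)$, and is the closure of the head. Thus $\Delta$ is disjoint from $\sigma_0$. Restricting (\ref{eq-tau}) to $\sigma_0$ gives $\mathcal{O}(\Lambda)\cong L$.

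Next we show that $\Delta$ is supported on tails. Pass to the strict henselization of $V$ at the generic point of $B$. Let $T$ be a side branch of the closed fibre, and $\Delta_T$ the part of $\Delta$ supported on $T$. By (\ref{eq-tau}), $\Delta$ has degree zero on each component of $T$. The rest of the fibre meets $T$ only through the head, which does not occur in $\Delta$. So $\Delta_T^2=0$. The intersection form is negative definite on a proper part of a fibre, hence $\Delta_T=0$.

Now push (\ref{eq-tau}) forward by $(\pi,f):\cC\to V\times X$, and apply the resulting correspondences to $\gamma$. The sections give $x^*\gamma$ and $z^*\gamma$, and $\pi^*\Lambda$ gives $\psi\eta$. For a prime component of $\Delta$ over $B$, choose a manifold $D$, generically finite over $B$, over whose function field a geometric component $E$ of its generic fibre is defined. The prime component then gives a rational multiple of $j_*\eta(E)$, or zero if $E$ is contracted. This proves (i).

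For (ii), write $\psi$ as a combination of prime divisors. Then $\psi\eta$ is a rational combination of classes $j_*j^*\eta$, where we may assume that all components of the generic fibre of $j^*\cC$ are defined over $\CC(D)$. By Lemma \ref{lem-spec}, $j^*\eta$ is the sum of their forms.
\end{proof}

\subsection{Positivity of \texorpdfstring{$\psi$}{psi}}\label{sec-pos}

\begin{lemma}\label{lem-pos}
Suppose that $x:V\to X$ is constant, and let $F\subset\CC(V)$ be the field of moduli of the generic member. Let $\Theta\neq0$ be a holomorphic $b$-form on $V$, let $\omega$ be a K\"ahler class, and let $0\leq A\leq\depth_F\Theta$. Then
\[
i^{b^2}\int_V\psi^A\,\Theta\,\overline{\Theta}\,\omega^{\dim V-A-b}>0 .
\]
\end{lemma}

\begin{proof}
By (\ref{eq-tau}), $\tau$ is a section of $\pi^*L^{-1}$ near $\sigma_0$, with zero divisor $\sigma_0$. For a regular function $u$ on an affine neighbourhood of the point $x$, expand along $\sigma_0$:
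\[
f^*u=\sum_{k\geq0}u_k\tau^k,\qquad u_k\in H^0(V,L^k).
\]

\textsc{Step 1}: $\psi$ is nef. Let $B\subset V$ be an irreducible curve. If the head over its general point is nonconstant, then some $u_k$ with $k\geq1$ does not vanish identically on $B$. If the head is constant, then on a finite cover of $B$ the bundle $L$ is pulled back from a cotangent line bundle on some $\Mbar_{0,r}$, which is nef. In both cases $\psi\cdot B\geq0$.

\textsc{Step 2}: Let $F_1\subset\CC(V)$ be the field of ratios of sections of the same power of $L$. We claim that $F$ is algebraic over $F_1$. Over $\overline{\CC(V)}$, trivialize $L$ so that one nonzero coefficient $u_k$ with $k\geq1$ equals 1. Then all coefficients of all the functions $f^*u$ lie in $\overline{F_1}$. A rational function of $\tau$ whose Taylor coefficients lie in $\overline{F_1}$ belongs to $\overline{F_1}(\tau)$. Since $\tau$ is a coordinate on the generic member, with the marked points at $0$ and $\infty$, this member is defined over $\overline{F_1}$. This proves the claim. By (\ref{eq-depth}), $\depth_{F_1}\Theta\geq A$.

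\textsc{Step 3}: The field $F_1$ is finitely generated. So for some $k$ it is the function field of the image of the rational map given by $|L^k|$. After blowing up $V$ we can write $k\psi=H+G$, where $H$ is the pull-back of the hyperplane class and $G$ is effective. Then
\[
(k\psi)^A-H^A=G\cdot\sum_{l=0}^{A-1}(k\psi)^lH^{A-1-l}.
\]
On any manifold, a top degree product of $i^{b^2}\Theta\wedge\overline\Theta$ with semipositive $(1,1)$-forms is pointwise nonnegative. By passing to the limit, its integral against a product of nef classes is nonnegative. Apply this to resolutions of the components of $G$. It follows that it suffices to prove the inequality with $H$ in place of $\psi$. Represent $H$ by the pull-back of the Fubini--Study form. The integrand is then nonnegative, and it is positive at a general point because $\depth_{F_1}\Theta\geq A$.
\end{proof}

\subsection{Curves with fixed ends}

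\begin{lemma}\label{lem-ends}
Let $x_0\neq z_0$ be points of $X(\CC)$ and let $N$ be an integer. There is a smooth connected variety $U$ with a family of irreducible two-pointed curves of some degree $d\geq N$, such that
\begin{itemize}
\item[(i)] $U\to\Mbar_{0,2}(X)$ is \'etale;
\item[(ii)] $(x,z):U\to X\times X$ is smooth of relative dimension $d-n-1$, and its image contains $(x_0,z_0)$;
\item[(iii)] the restriction of $\eta$ to the fibres of $(x,z)$ vanishes nowhere.
\end{itemize}
\end{lemma}

\begin{proof}
\textsc{Step 1}: There is a rational curve with $\eta\neq0$. Join $x_0$ to a generic point by a rational curve, and spread it out over a manifold $V$. Then $x$ is constant and $z$ is surjective. So $z^*\gamma-x^*\gamma=z^*\gamma\neq0$, and Lemma \ref{lem-relation} (ii) gives the claim.

\textsc{Step 2}: There is a free rational curve with $\eta\neq0$. Otherwise, apply Lemma \ref{lem-facts} (iv) to the curve of Step 1. The teeth have $\eta=0$, and so does the comb by Lemma \ref{lem-spec}. Then the handle has $\eta=0$, a contradiction.

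\textsc{Step 3}: Call a rational curve \emph{admissible} if it is very free, has degree at least $N$, and maps $0$ to $x_0$ and $\infty$ to $z_0$. We claim that some admissible curve has $\eta\neq0$. Let $C$ be the curve of Step 2. By Lemma \ref{lem-facts} (iii) there is a very free curve $T$ mapping $0,\infty,1$ to $x_0$, $z_0$ and a point of $C$. After composing with $t\mapsto t^k$ we may assume that $T$ is admissible. Glue $T$ and $C$ at that point. Since $C$ is free and $T$ is very free, Lemma \ref{lem-facts} (v) applies, and $T\cup C$ deforms to an admissible curve. If all admissible curves had $\eta=0$, we would get $\eta(T)=0$ and $\eta(T)+\eta(C)=0$, a contradiction.

\textsc{Step 4}: Lift the curve of Step 3 to a $K$-point of a connected \'etale chart $U$ of the locus of irreducible very free curves in $\Mbar_{0,2}(X)$. Then (i) and (ii) hold by Lemma \ref{lem-facts} (ii). This $K$-point lies in the fibre over $(x_0,z_0)$. By Lemma \ref{lem-spec}, $\eta$ does not restrict to zero on that fibre. We obtain (iii) by shrinking $U$.
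\end{proof}

\section{The recursion}\label{sec-rec}

Fix a base point $o\in X(\CC)$.

\begin{definition}
A \emph{configuration} over $K$ consists of a finite list $C_1,\dots,C_s$ of rational curves over $K$ and a point $z\in X(K)$, such that $z=o$ or $z$ is joined to $o$ by a chain of some of these curves. Its \emph{degree} is $\delta=\sum_i\deg C_i$. We say that it \emph{has level $m$} if there are indices $k_1,\dots,k_m$, not required to be distinct, such that
\begin{equation}\label{eq-level}
\Omega=\eta(C_{k_1})\wedge\dots\wedge\eta(C_{k_m})\neq0
\qquad\text{and}\qquad
\depth_z\Omega\geq\delta-pm .
\end{equation}
\end{definition}

The empty list, with $z=o$ and $\Omega=1$, has level $0$.

\begin{proposition}\label{prop-rec}
If there is a configuration of level $m$, then there is a configuration of level $m+1$.
\end{proposition}

\begin{proof}
Take a configuration satisfying (\ref{eq-level}), and put $a=\depth_z\Omega$. Choose a shortest chain from $o$ to $z$. Mark on each of its curves the two points at which the chain enters and leaves it, and mark two arbitrary points on each of the other curves. Spread out over a manifold $Y$, so that the $C_i$ become families of two-pointed stable maps and $z$ becomes a morphism $Y\to X$.

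\textsc{Step 1}: \emph{Adding a curve.} Choose $z_0\in z(Y)$ and $x_0\neq z_0$. Take $U$ as in Lemma \ref{lem-ends}, with $d\geq n+p+1$, and put
\[
e=d-n-1,\qquad A=a+e-(p-1)=a+d-n-p\geq1 .
\]
The fibre product $U\times_XY$ over the two maps $z$ is nonempty, and it is smooth over $X\times Y$ of relative dimension $e$. Choose a manifold $V$ whose function field is a finite extension of that of a component of $U\times_XY$. We can arrange that $V\to Y$ is a morphism, and that the family over $U$ extends to a family $C_0$ of two-pointed stable maps over $V$. Let $x,z,\psi$ be attached to $C_0$ as in Section \ref{sec-two}, and let $\eta_0$ be its form. The map $z$ is the one pulled back from $Y$. We also pull back $C_1,\dots,C_s$ and $\Omega$ to $V$.

Let $W$ be a connected component of a general fibre of $x:V\to X$, and let $F$ be the field of moduli of $C_0$ over $\CC(W)$. Then $W$ is smooth, $W\to Y$ is surjective of relative dimension $e$, and $\eta_0$ is nonzero on its generic fibre. Choose $u_1,\dots,u_a\in\CC(z)\subset F$ with
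\[
\Omega\wedge du_1\wedge\dots\wedge du_a\neq0 .
\]
This form comes from $Y$. Choose also rational functions $v_1,\dots,v_{e-p+1}$ on the image of $W$ in $U$ such that
\[
\eta_0\wedge dv_1\wedge\dots\wedge dv_{e-p+1}\neq0\quad\text{in }\Omega^e_{\CC(W)/\CC(Y)} .
\]
The wedge product of the two displayed forms is nonzero. The $v_i$ are algebraic over $F$ by Lemma \ref{lem-ends} (i). So $\Theta=(\eta_0\wedge\Omega)|_W$ is nonzero and $\depth_F\Theta\geq A$. Apply Lemma \ref{lem-pos} to $W$, with a K\"ahler class restricted from $V$, and sum over the components $W$. We get
\begin{equation}\label{eq-nonzero}
x^*\pt\cdot\psi^A\cdot\eta_0\cdot\Omega\neq0\quad\text{in }H^*(V).
\end{equation}

\textsc{Step 2}: \emph{Breaking.} Sum Lemma \ref{lem-relation} (ii) along the chain from $o$ to $z$. Since $o$ is constant, $z^*\gamma$ is a combination of component classes of $C_1,\dots,C_s$. By Lemma \ref{lem-relation} (i) for $C_0$, we then have
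\[
\psi\eta_0=-x^*\gamma+\sum_\nu c_\nu\,j_{\nu*}\eta(E_\nu),\qquad c_\nu\in\QQ,
\]
where each $j_{\nu*}\eta(E_\nu)$ is a tail class of $C_0$ or a component class of some $C_i$ with $i\geq1$. Substitute this into (\ref{eq-nonzero}). The first term drops out because $\pt\cdot\gamma=0$. By the projection formula, one of the other terms, say $j_*\eta(E)$ with $j:D\to V$, satisfies
\begin{equation}\label{eq-onD}
j^*\big(x^*\pt\cdot\psi^{A-1}\big)\cdot\eta(E)\cdot j^*\Omega\neq0\quad\text{in }H^*(D).
\end{equation}
This remains true when $D$ is replaced by an alteration. So we may assume that all components and nodes of the generic fibres of $j^*C_0,\dots,j^*C_s$ are defined over $\CC(D)$.

\textsc{Step 3}: \emph{The new configuration.} Let $K'=\overline{\CC(D)}$, and let $C_i'$ be the fibre of $j^*C_i$ over $K'$. Denote by $d_h$, $d_t$, $d_b$ the degrees of the head, the tail, and the union of the side branches of $C_0'$. Thus $d=d_h+d_t+d_b$. Let $\sigma'$ be the point where the tail meets the head, or $\sigma'=\sigma_\infty$ if the tail is empty. Let $z'\in X(K')$ be its image.

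List the nonconstant components of $C_1',\dots,C_s'$ and of the tail of $C_0'$. They join $o$ to $z'$. So together with $z'$ they form a configuration, of degree
\[
\delta'=\delta+d_t .
\]
The curve $E$ is in this list. By Lemma \ref{lem-spec}, each factor of $j^*\Omega$ is a sum of forms of curves in the list. Expanding (\ref{eq-onD}), we find a wedge product $\Omega'$ of $m+1$ forms of curves in the list such that
\begin{equation}\label{eq-new}
j^*\big(x^*\pt\cdot\psi^{A-1}\big)\cdot\Omega'\neq0\quad\text{in }H^*(D).
\end{equation}
In particular $\Omega'\neq0$, and $x\circ j$ is surjective. So the head of $C_0'$ passes through a generic point of $X$.

\textsc{Step 4}: \emph{The depth.} Suppose that $C_0'$ has $r$ side branches. Mark the head by $\sigma_0$, $\sigma'$ and the $r$ points where the side branches are attached. This is a stable map. Let $F'$ be its field of moduli, which contains $\CC(z')$.

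After an alteration of $D$, the family $j^*C_0$ is obtained by gluing a family of marked heads to families of branches. The classes $j^*\psi$ and $j^*x^*\pt$ depend only on the family of heads. After a further alteration, they are therefore pulled back from classes of types $(1,1)$ and $(n,n)$ on a resolution of the image of $D$ in the coarse moduli space of heads. By (\ref{eq-new}) and Lemma \ref{lem-depth},
\begin{equation}\label{eq-lower}
\depth_{F'}\Omega'\geq A-1+n .
\end{equation}

We claim that
\begin{equation}\label{eq-upper}
\trdeg\big(F'/\CC(z')\big)\leq d_h+d_b-1 .
\end{equation}
By stability, each side branch has a nonconstant component through the image of its attaching point. If this image is generic, the branch has degree at least 2, by Lemma \ref{lem-facts} (i) and the nefness of $-K_X$.

If the head is constant, its moduli point lies in $\Mbar_{0,r+2}\times X$, with second coordinate $z'$. So the transcendence degree is at most $r-1$. All the side branches are attached at a generic point, hence $r\leq d_b$, and (\ref{eq-upper}) holds.

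If the head is nonconstant, it is free. Let $F''$ be its field of moduli with only $\sigma_0$ and $\sigma'$ marked. By Lemma \ref{lem-facts} (ii),
\[
\trdeg\big(F''/\CC(z')\big)\leq d_h-1 .
\]
Each further marked point adds at most 1 to the transcendence degree. Consider a side branch of degree 0. Its attaching point is not mapped to a generic point, so it is mapped into a proper closed subvariety of $X$ defined over $\CC$. The head is not contained in this subvariety, and so meets it in finitely many points. Hence this marked point adds nothing. There are at most $d_b$ side branches of positive degree, and (\ref{eq-upper}) follows.

Combining (\ref{eq-depth}), (\ref{eq-lower}) and (\ref{eq-upper}), we obtain
\[
\depth_{z'}\Omega'\ \geq\ A+n-d_h-d_b\ =\ a+d_t-p\ \geq\ \delta'-p(m+1).
\]
So the new configuration has level $m+1$.
\end{proof}

\section{Generation theorems and examples}\label{sec-main}

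\subsection{Proofs of the main results}

\begin{theorem}\label{thm-p}
Let $p\geq2$ be even. There are finitely many families $S_1,\dots,S_l$ of rational curves of degree at most $p$ on $X$ such that the cylinder map $H^{p,1}(X)\to\bigoplus_iH^0(S_i,\Omega_{S_i}^{p-1})$ is injective.
\end{theorem}

\begin{proof}
Let $0\neq\gamma\in H^{p,1}(X)$. By Proposition \ref{prop-rec} there is a configuration of level $m=n+1$. The forms $\eta(C_i)$ have odd degree $p-1$, so their squares vanish. Hence the indices $k_1,\dots,k_m$ in (\ref{eq-level}) are distinct. All the curves have nonnegative degree, so
\[
\sum_{i=1}^m\deg C_{k_i}\ \leq\ \delta\ \leq\ pm+\depth_z\Omega\ \leq\ pm+n\ <\ (p+1)m .
\]
Thus some $C_{k_i}$ has degree at most $p$, and it has $\eta(C_{k_i})\neq0$. Spreading it out gives a family of rational curves of degree at most $p$ whose cylinder map does not kill $\gamma$. Since $H^{p,1}(X)$ is finite dimensional, finitely many families suffice.
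\end{proof}

\begin{theorem}\label{thm-J}
There are finitely many families $S_1,\dots,S_l$ of rational curves of degree at most $2$ on $X$ such that $\prod_i\Alb(S_i)\to J(X)$ is surjective.
\end{theorem}

\begin{proof}
Since $X$ is rationally connected, $H^{3,0}(X)=0$. So the cotangent space of $J(X)$ at the origin is $H^{2,1}(X)$. The codifferential of the Abel--Jacobi homomorphism is the cylinder map, and we apply Theorem \ref{thm-p} with $p=2$.
\end{proof}

\begin{corollary}\label{cor-lines}
Suppose $-K_X=rH$ with $H$ an ample divisor, and let $p$ be even with $2\leq p<2r$. Then the curves in Theorem \ref{thm-p} satisfy $H\cdot C=1$. In particular, if $r=2$, then $J(X)$ is generated by families of such curves.
\end{corollary}

\begin{proof}
We have $0<r\,H\cdot C\leq p<2r$.
\end{proof}

\begin{corollary}\label{cor-chow}
If $n=3$, every homologically trivial $1$-cycle on $X$ is rationally equivalent to an integral combination of rational curves of degree at most $2$.
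\end{corollary}

\begin{proof}
Since $\CH_0(X)=\ZZ$, the Abel--Jacobi map $\CH^2(X)_{\mathrm{hom}}\to J(X)$ is an isomorphism (\cite[Theorem 1]{BS83}, \cite{Mur85}). The 0-cycles of degree zero on $S_i$ surject onto $\Alb(S_i)$. By Theorem \ref{thm-J}, every class in $\CH^2(X)_{\mathrm{hom}}$ is then an integral combination of members of the families $S_i$. The components of these members are rational, and they have degree at most 2 because $-K_X$ is nef.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex-sharp}
Let $p\in\{2,4,6\}$, and let $X$ be a smooth sextic hypersurface in the weighted projective space $\PP(1^{p+1},2,3)$. It is a Fano manifold of dimension $p+1$ and index $p$, so every curve on it has degree at least $p$. The group $H^{p,1}(X)$ is the part of degree $6-p$ of the Jacobian ring (\cite[\S4.3]{Dol82}), which is nonzero. So the bound in Theorem \ref{thm-p} is optimal for these $p$.
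\end{example}

\begin{example}
Let $B\subset\PP^5$ be a smooth curve of positive genus, cut out as a scheme by quadrics. Let $X$ be the blow-up of $\PP^5$ along $B$, with hyperplane class $H$ and exceptional divisor $E$. Then $-K_X=3(2H-E)$ is nef and $J(X)\cong J(B)$. The lines in the fibres of $E\to B$ generate $J(X)$, but they have degree 3. All degrees on $X$ are divisible by 3, so Theorem \ref{thm-J} says that $J(X)$ is also generated by rational curves of degree 0. The proper transforms of the secant lines of $B$ form such a family. Thus curves of degree 0 cannot be left out when $-K_X$ is only nef.
\end{example}

\end{document}
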